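\documentclass[a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\W}{\operatorname{W}}
\newcommand{\I}{\operatorname{I}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}

\title{Marshall's signature conjecture for spaces of orderings}
\author{Claude}
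\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over a formally real field, a quadratic form all of whose signatures are divisible by $2^n$ lies, up to torsion, in the $n$-th power of the fundamental ideal. Marshall asked whether this remains true in the Witt ring of an abstract space of orderings. We show that it does, without any finiteness or realizability assumption. The proof compares a space of orderings with the real points of a rational variety, by means of continuous maps that take at most two values on each fan.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a formally real field, the signature turns a quadratic form into a continuous integer-valued function on the space of orderings. Forms in the $n$-th power of the fundamental ideal give functions divisible by $2^n$. The converse, up to torsion, was conjectured by Marshall and is also known as Lam's Open Problem~B \cite{Lam}. Dickmann and Miraglia proved it, first for Pythagorean fields \cite{DM98} and then for all preordered fields \cite{DM03}, using the solution of the Milnor conjectures \cite{Voe,OVV}.

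The statement makes sense for every space of orderings $(X,G)$ in the sense of Marshall \cite{Mar96}, or equivalently for every reduced special group \cite{DM00}. In this generality it is Question~3 of \cite{Mar02}. It is easy for $n\le 2$, and it is known for spaces of stability index at most three, cf.\ \cite[\S1]{GM15}. The proof for fields does not carry over, because an abstract space has no Galois cohomology. Nor is there a general principle reducing such questions to finite subspaces, since the pp conjecture is false \cite{GM07}.

Our goal is to answer Marshall's question in full.

\begin{theorem}\label{main}
Let $(X,G)$ be a space of orderings and let $n\ge 0$. An element of the Witt ring $\W(X)$ lies in $\I^n(X)$ if and only if all its signatures are divisible by $2^n$.
\end{theorem}

In particular, this holds for the spaces of orderings of skew fields, ternary fields and semilocal rings. As an application, we obtain a bound on the number of Pfister forms needed to write a form in $\I^n(X)$ which is independent of $X$, see Corollary~\ref{cor}.

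The idea is to transport an identity of quadratic forms from a rational function field to $X$ along a continuous map from $X$ to the real points of a variety. We use maps under which every four-element fan collapses to two pairs, and call them admissible. We show that an approximately admissible map is close to an admissible one. The identity over the function field involves singular hypersurfaces, so admissible maps have to be lifted along blow-ups. We construct such lifts after attaching finitely many arcs to the centre. The identity may fail over the arcs, but the error is supported on a set of dimension two, and Br\"ocker's theorem on basic sets shows that it lies in $\I^n(X)$ for $n\ge3$.

\begin{remark}
The theorem of Dickmann and Miraglia is an input to the proof, for the fields $\R(y_1,\dots,y_d)$. We make no claim on realizability by fields, nor on the stronger conjecture that multiplication by the class of $-1$ is injective on the mod~$2$ Milnor K-theory of a reduced special group.
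\end{remark}

\emph{Structure of the paper:} Section~\ref{s:prelim} collects the results on spaces of orderings that we use. Admissible maps are constructed in Section~\ref{s:adm} and are equipped with sign data in Section~\ref{s:walls}. Their compatibility with blow-ups is the subject of Section~\ref{s:blow}. Section~\ref{s:mono}, which does not involve $X$, provides a suitable form of resolution of singularities. Theorem~\ref{main} is proved in Section~\ref{s:proof}.

\section{Preliminaries and notation}\label{s:prelim}

Distances in $\R^N$ are measured in the maximum norm. We use standard facts on semialgebraic sets, such as triangulation, neighbourhood retractions and dimension theory, as in \cite{BCR}. Semialgebraic maps and sections are continuous.

\subsection{Recollections on spaces of orderings}

Let $(X,G)$ be a space of orderings \cite[Chapter~2]{Mar96}. Thus $G$ is a group of functions $X\to\{\pm1\}$ containing $-1$, and $X$ is a closed subset of the character group of $G$. Call $u,v\in G$ \emph{disjoint} if they are nowhere both equal to $-1$. One of the axioms says that a character $x$ with $x(-1)=-1$ belongs to $X$ unless $x(u)=x(v)=-1$ for some disjoint $u,v$.

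We identify forms with their signatures. So $\W(X)$ is the ring of functions $X\to\Z$ generated by $G$, and $\I^n(X)$ is additively generated by the Pfister forms $\prod_{i=1}^n(1-g_i)$.

A nonempty intersection of sets $\{g=1\}$ is a \emph{subspace}; it is a space of orderings with the restricted group. Every finite subset lies in a finite subspace. A finite intersection of sets $\{g=1\}$ is \emph{basic}. A \emph{fan} is a subspace closed under products of three elements. A \emph{square} is a quadruple $(x_1,x_2,x_3,x_4)\in X^4$ with product $1$. It is either a four-element fan, or it is \emph{degenerate}, i.e.\ a permutation of some $(x,x,y,y)$. The squares form a compact space.

\begin{theorem}[Marshall, Br\"ocker]\label{known}\leavevmode
\begin{enumerate}[(a)]
\item A finite space $F$ with more than one point is either a direct sum of two spaces, in which case every nondegenerate square lies in one summand, or there is a character $t\ne1$ such that $Ft=F$ and $F/\{1,t\}$ is a space of orderings.
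\item A continuous function $X\to\{\pm1\}$ whose product over every square is $1$ belongs to $G$.
\item Let $A,B\subset X$ be clopen. If for each finite subspace $F$ some element of $G$ is $1$ on $A\cap F$ and $-1$ on $B\cap F$, then some element of $G$ is $1$ on $A$ and $-1$ on $B$.
\item If $C$ is basic and $|F|$ divides $2^k|C\cap F|$ for every finite fan $F$, then $C$ is an intersection of $k$ sets $\{g=1\}$.
\end{enumerate}
\end{theorem}

See \cite[Theorem~4.2.2]{Mar96} for (a), \cite{Mar80} or \cite[\S3.2]{Mar96} for (b), and \cite[\S IV.7]{ABR} for (c) and (d).

\begin{theorem}[Dickmann--Miraglia \cite{DM03}]\label{DM}
Theorem~\ref{main} holds if $X$ is the space of those orderings of a field which contain a given proper preordering.
\end{theorem}

\subsection{Envelopes}

A square has three \emph{pairings}, i.e.\ partitions into two pairs. The pairing $\{x_1,x_2\},\{x_3,x_4\}$ has \emph{direction} $x_1x_2=x_3x_4$. For a character $t\neq1$ put $X_t=X\cap Xt$. Any $x,y\in X_t$ give a square $(x,xt,y,yt)$; we use this constantly. The \emph{envelope} of a nondegenerate square $P$ with directions $s,t,st$ is
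\[
E(P)=X_s\cup X_t\cup X_{st}.
\]
The relation $x\in E(P)$ is closed. Hence the union of the envelopes of a compact set of nondegenerate squares is closed. The following lemma is a form of the structure theory of \cite[Chapter~4]{Mar96}.

\begin{lemma}\label{env}\leavevmode
\begin{enumerate}[(a)]
\item $E(P)=X_r$ for one of the directions $r$ of $P$.
\item Two envelopes are disjoint or nested.
\item If $X_s\subset X_r$, then $X_s$ is stable under multiplication by $r$.
\item If $P\subset X_r$, then $X_r\subset E(P)$ or $X_r$ is an envelope.
\end{enumerate}
\end{lemma}

\begin{proof}
A failure of (a) or (b) involves finitely many points, so we may assume that $X$ is finite and argue by induction using Theorem~\ref{known}(a). In a direct sum, a nondegenerate square and its envelope lie in one summand. Suppose $Xt=X$. If $t$ is a direction of $P$, then $E(P)=X_t=X$. Otherwise $P$ maps to a nondegenerate square in $X/\{1,t\}$, and its three sets $X_r$ are the preimages of the corresponding sets there. This proves (a) and (b).

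For (c), let $x\in X_s$. Then $x,xs\in X_r$, so $xr,xrs\in X$.

For (d), write $E(P)=X_s$ as in (a), assume $r\ne s$, and take $x\in P$. The envelope of $(x,xs,xr,xsr)$ is $X_r$, $X_s$ or $X_{sr}$. In the first two cases we are done. In the last, $X_r$ is stable under $r$ and, by (c), under $sr$. So $X_r\subset X_s$.
\end{proof}

\section{Admissible maps}\label{s:adm}

In this section we construct continuous maps from $X$ to Euclidean spaces and tori which are compatible with fans.

\begin{definition}
A subset of $X$ is \emph{even} if it contains an even number of entries of every square. A map $\xi$ on $X$ is \emph{admissible} if every square has a pairing such that $\xi$ is constant on each pair. A map to $\R^N$ is \emph{$\varepsilon$-admissible} if every square has a pairing such that the map varies by at most $\varepsilon$ on each pair.
\end{definition}

A map is admissible if and only if its fibres are even, and then all preimages are even. Even sets are closed under complements and symmetric differences. By Theorem~\ref{known}(b), the clopen even sets are the sets $\{g=1\}$. For admissible $\xi$ and any $r\neq 1$, either $\xi(xr)=\xi(x)$ for all $x\in X_r$, or $\xi$ takes exactly two values on $X_r$ and $r$ interchanges them. In the second case we say that $r$ \emph{moves} $\xi$.

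\subsection{Separation of even sets}

\begin{lemma}\label{steps}
Let $B\subset O\subset X$ with $B$ closed and $O$ open, and let $\Pi,\Pi'$ be open sets of squares with a chosen pairing. Assume that every square in $B$ has a pairing in $\Pi'$, and that every square meeting both $B$ and $X\setminus B$ has a pairing in $\Pi$ with one pair in $B$ and the other in $X\setminus B$.

Then for each $\eta>0$ there is a locally constant $\tau\colon X\to[0,1]$, equal to $1$ on $B$ and to $0$ outside $O$, such that every square on which $\tau$ is not identically zero satisfies one of the following:
\begin{enumerate}[(i)]
\item it has a pairing in $\Pi'$, and $\tau$ varies by at most $\eta$ on the square;
\item it has a pairing in $\Pi$, and $\tau$ varies by at most $\eta$ on each of its two pairs.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $N\ge1/\eta$. We choose clopen sets $O\supset O_0\supset\dots\supset O_N\supset B$ such that a square meeting $O_{k+1}$ either lies in $O_k$ and has a pairing in $\Pi'$, or has a pairing in $\Pi$ with one pair in $O_k$ and the other disjoint from $O_{k+1}$. Given $O_k$, every sufficiently small $O_{k+1}$ will do, as otherwise a limit of counterexamples would contradict the hypothesis.

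Put $\tau(x)=k/N$, where $k$ is the largest index with $x\in O_k$, and $\tau=0$ outside $O_0$. Apply the alternative to the largest $k+1$ such that the given square meets $O_{k+1}$. The first case gives (i). In the second case $\tau$ varies by at most $1/N$ on the first pair. If the second pair meets $O_{l+1}$, then $l<k$ and three points of the square lie in $O_{l+1}$. The alternative for $l$ then puts all four in $O_l$. This gives (ii).
\end{proof}

\begin{lemma}\label{level}
Let $h\colon X\to\R$ be continuous and $\varepsilon$-admissible, $\varepsilon>0$. For every $a\in\R$ there is a clopen even set $C$ with $\{h\le a\}\subset C\subset\{h<a+8\varepsilon\}$.
\end{lemma}

\begin{proof}
First let $F$ be a finite space with an $\varepsilon$-admissible function $h$. Let $T$ be a group of characters such that $FT=F$, the quotient $F/T$ is a space of orderings, and $h$ varies by at most $3\varepsilon$ on each $T$-orbit. We show by induction on $|F/T|$ that there is a $T$-stable even set between $\{h\le0\}$ and $\{h\le7\varepsilon\}$.

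If $F/T$ is a point, take $F$ or $\emptyset$. If it is a direct sum, take the union of the sets obtained for the two summands. Otherwise Theorem~\ref{known}(a) enlarges $T$, and induction applies unless $h(xt)-h(x)>3\varepsilon$ for some $x$ and some $t$ with $Ft=F$. In that case the squares $(x,xt,y,yt)$ show that $F$ is the union of two parts, on which $h$ is within $\varepsilon$ of $h(x)$ and of $h(xt)$, respectively. The gap between them exceeds $\varepsilon$, so both parts are even. If $h(xt)-h(x)\le5\varepsilon$, take $F$ or $\emptyset$. If not, the gap exceeds $3\varepsilon$, both parts are $T$-stable, and we take the union of those which meet $\{h\le0\}$.

Now choose clopen sets $A,B\subset X$ with
\[
\{h\le a\}\subset A\subset\{h<a+\varepsilon/3\},\qquad
\{h\ge a+8\varepsilon\}\subset B\subset\{h>a+23\varepsilon/3\}.
\]
By the finite case with $T=1$, applied to $h-a-\varepsilon/3$, they are separated on each finite subspace. Apply Theorem~\ref{known}(b) and (c).
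\end{proof}

\begin{corollary}\label{ury}
Every neighbourhood of a closed even set $B$ contains a clopen even set containing $B$. In particular, nonempty closed even sets are subspaces.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{steps} with $\eta<1/8$ and no condition on the pairings, and then Lemma~\ref{level} to $1-\tau$.
\end{proof}

\subsection{Rectification}

Given a map $\xi=(\xi_i)\colon X\to(\Z/N)^m$, call a pairing \emph{short} if each $\xi_i$ changes by $0$ or $\pm1$ on each pair. Call $\xi$ a \emph{grid map} if each $\xi_i$ is continuous and admissible and every square has a short pairing.

\begin{lemma}\label{halve}
For $N\ge3$ and any grid map $\xi\colon X\to(\Z/N)^m$, there is a grid map $\xi'\colon X\to(\Z/2N)^m$ with $\xi_i'(x)\in\{2\xi_i(x),2\xi_i(x)+1\}$ for all $i$ and $x$.
\end{lemma}

\begin{proof}
(1) If $\xi$ is constant on one pair of a square, it is constant on the other, and this pairing will be short for any choice of $\xi'$. So consider the compact set of squares $P$ on which $\xi$ is injective. Call a pairing of $P$, with direction $t$, \emph{safe} if it is short and every $\xi_i$ moved by $t$ takes only two values on $E(P)$.

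Safe pairings exist. Write $E(P)=X_r$ as in Lemma~\ref{env}(a). If the pairing with direction $r$ is short, it is safe. Otherwise $N\ge4$; let $t$ be the direction of a short pairing, and suppose $t$ interchanges the values $a,a+1$ of $\xi_i$. If $r$ moves $\xi_i$, we are done. If not, take $x\in P$ and $y\in X_r$. A short pairing of $(x,xr,y,yr)$ cannot have direction $r$, so $\xi_i(y)-\xi_i(x)\in\{0,\pm1\}$. Since $\xi_i(x)$ can be either $a$ or $a+1$, we get $\xi_i(y)\in\{a,a+1\}$.

Safety is an open condition. Shrinking a finite open cover, we find a compact set $\cD$ of safely paired squares which contains a pairing of every square on which $\xi$ is injective.

(2) Fix $i$. Let $\cD_a\subset\cD$ consist of the pairings whose direction interchanges the values $a,a+1$ of $\xi_i$. Let $H_a$ be the union of the sets $E(P)$ with $P\in\cD_a$ and of the sets $X_r$ such that $r$ moves $\xi_i$ and $X_r$ contains some $P\in\cD_a$. This set is closed, and $\xi_i(H_a)\subset\{a,a+1\}$. By Lemma~\ref{env}(d), it is a union of envelopes each of which contains a member of $\cD_a$. Thus $H_a\cap H_{a-1}=\emptyset$ by Lemma~\ref{env}(b).

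The set $A=H_a\cap\{\xi_i=a\}$ is even. Indeed, let $Q$ be a nondegenerate square meeting $H_a$, and write $E(Q)=X_r$ with $r$ a direction of $Q$. If $Q\subset H_a$, use that $\{\xi_i=a\}$ is even. Otherwise each of the above envelopes that meets $Q$ lies in $X_r$, hence is $r$-stable. Moreover, $r$ does not move $\xi_i$, since otherwise $X_r\subset H_a$. So $A\cap Q$ is $r$-stable.

(3) Choose a clopen even set between $A$ and $\{\xi_i=a\}\setminus H_{a-1}$. Define $\xi_i'$ to be $2a+1$ on this set and $2a$ on the rest of $\{\xi_i=a\}$. Then $\xi_i'$ is admissible, and it takes the values $2a+1,2a+2$ on the members of $\cD_a$. Hence all pairings in $\cD$ are short for $\xi'$.
\end{proof}

\begin{theorem}\label{rect}\leavevmode
\begin{enumerate}[(a)]
\item For any grid map $\xi\colon X\to(\Z/N)^m$, $N\ge3$, there is a continuous admissible map $\theta\colon X\to(\R/N\Z)^m$ with $\theta_i\in[\xi_i,\xi_i+1]$.
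\item Every continuous $\varepsilon$-admissible map $h\colon X\to\R^m$ is within $18\varepsilon$ of a continuous admissible map.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Iterate Lemma~\ref{halve}, rescale, and take the uniform limit. One of the three pairings of a given square is short infinitely often.

(b) Choose clopen even sets $\{h_i\le9k\varepsilon\}\subset C_{i,k}\subset\{h_i<(9k+8)\varepsilon\}$ for $k\in\Z$, and let $\xi_i(x)$ be the least $k$ with $x\in C_{i,k}$. If $h_i$ changes by at most $\varepsilon$ on a pair, then $\xi_i$ changes by at most $1$. Apply (a) with $N$ large, lift to $\R^m$, and multiply by $9\varepsilon$.
\end{proof}

\section{Wall systems}\label{s:walls}

We now add sign data. A point of $X$ which is mapped to a hypersurface should remember on which side of it it lies.

\begin{definition}
A \emph{wall system} is a compact semialgebraic set $K$ with a finite family of \emph{walls} $(L_j,s_j)_{j\in J}$, each consisting of a semialgebraic Euclidean line bundle and a semialgebraic section.

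Let $\widetilde K$ be the space of tuples $a=(k,(o_j))$ with $k\in K$ and $o_j$ a unit vector in $L_{j,k}$. For $S\subset J$, let $a^S$ be obtained by reversing the $o_j$ with $j\in S$. We call $a$ a \emph{chamber} if $\langle s_j(k),o_j\rangle\ge0$ for all $j$, and write $\widehat K$ for the space of chambers. Let $\cQ(K)\subset\widehat K^4$ be the closed set of permutations of quadruples of chambers of the form $(a,a^S,b,b^S)$.

An \emph{$X$-point} of $K$ is a continuous map $\zeta\colon X\to\widehat K$ which sends squares into $\cQ(K)$. We write $\zeta=(\xi,(o_j))$.

A \emph{labelling} is a locally constant map $\ell\colon\widetilde K\to V=\{\pm1\}^m$ such that $\ell(a^{\{j\}})=\gamma_j\ell(a)$ for constants $\gamma_j\in V$.
\end{definition}

For an $X$-point, the map $\xi\colon X\to K$ is admissible, and the coordinates of $\ell\zeta$ belong to $G$. So if $\Phi\colon V\to\Z$ is an integral combination of characters, then $\Phi\ell\zeta\in\W(X)$.

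Over a subset of $K$ of sufficiently small diameter, we identify the fibres of $L_j$ in the obvious way; we call such subsets \emph{small}. Suppose a square is sent to a quadruple of the form $(a,a^S,b,b^S)$ over a small set. Then the product of its four values of $o_j$ is $1$. Hence, for \emph{each} of its pairings, the two pairs reverse the same $o_j$.

\begin{proposition}\label{approx}
Let $K$ be a labelled wall system. There is a $\delta>0$ such that, for every continuous $\zeta\colon X\to\widehat K$ sending all squares to within $\delta$ of $\cQ(K)$, there is an $X$-point $\zeta'$ with $\ell\zeta'=\ell\zeta$.
\end{proposition}

\begin{proof}
Triangulate $K$ finely, with the zero sets of the $s_j$ as subcomplexes. Define $\kappa\colon K\to K$ by subtracting a small constant from all barycentric coordinates, replacing negative values by zero and renormalizing. There is a $\delta_1>0$ such that $\kappa$ maps the $\delta_1$-ball around any $k$ into the smallest closed simplex containing $k$.

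The projection $\xi$ of $\zeta$ to $K\subset\R^N$ is $2\delta$-admissible. Apply Theorem~\ref{rect}(b), a neighbourhood retraction onto $K$, and $\kappa$. For small $\delta$ this gives a continuous admissible $\xi'$ such that $\xi'(x)$ lies in the smallest closed simplex containing $\xi(x)$. Transporting $\zeta(x)$ to $\xi'(x)$ gives a chamber $\zeta'(x)$ with the same label.

Given a square, choose a pairing with $\xi'$ constant on each pair. Either this is the pairing exhibiting the $\zeta$-image as close to $\cQ(K)$, or all four points lie over a small set. In both cases the two pairs reverse the same $o_j$.
\end{proof}

The proposition also applies to maps into a compact metric space containing $\widehat K$ to which $\ell$ extends continuously. Indeed, since $X$ is totally disconnected, a map with image close to $\widehat K$ is close to a locally constant map into $\widehat K$.

\begin{lemma}\label{signs}
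Let $\zeta$ be an $X$-point of $K$, let $L$ be a tensor product of some of the $L_j$, and let $o$ be the corresponding product of the $o_j$. For any semialgebraic section $s$ of $L$ and any $\delta>0$, there is a $g\in G$ with $\langle s\circ\xi,go\rangle\ge-\delta$. The system obtained by adding the wall $(L,s)$ has an $X$-point which induces the same map $\ell\zeta$.
\end{lemma}

\begin{proof}
Choose a unit vector $u(k)\in L_k$ for each $k$, not necessarily continuously, with $\langle s,u\rangle\ge0$. The function $\langle u\circ\xi,o\rangle$ has product $1$ on every square. Therefore the open sets on which $h=\langle s\circ\xi,o\rangle$ is positive, respectively negative, are separated by $G$ on every finite subspace. Apply Theorem~\ref{known}(c) to clopen neighbourhoods of $\{h\ge\delta\}$ and $\{h\le-\delta\}$ inside these open sets.

The map $(\zeta,go)$ sends squares to quadruples of the form $(a,a^S,b,b^S)$. As $\delta\to0$, these approach quadruples of chambers. The last claim thus follows from Proposition~\ref{approx}.
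\end{proof}

\begin{lemma}\label{perturb}
Assume Theorem~\ref{main} for $n-1$ and all spaces of orderings. Let $\Phi$ be an integral combination of characters of $V$ which is divisible by $2^n$ on $\ell(\widehat K)$, and let $\zeta$ be an $X$-point of $K$. If $K'$ is obtained by replacing the $s_j$ by sufficiently close sections $s_j'$, then $\ell(\widehat{K'})\subset\ell(\widehat K)$, and $K'$ has an $X$-point $\zeta'$ with
\[
\Phi\ell\zeta'\equiv\Phi\ell\zeta\mod\I^n(X).
\]
\end{lemma}

\begin{proof}
By compactness, there is a $\delta>0$ such that all tuples with $\langle s_j,o_j\rangle\ge-2\delta$ have labels in $\ell(\widehat K)$. Suppose $|s_j'-s_j|<\delta$. Lemma~\ref{signs} gives $g_j\in G$ with $\langle s_j'\circ\xi,g_jo_j\rangle\ge-\delta'$, where $\delta'\le\delta$ is so small that Proposition~\ref{approx} applies to $K'$.

Replace the $o_j$ by $g_jo_j$ one at a time. All the resulting forms are divisible by $2^n$. One replacement changes the form by $(g_j-1)\varphi_1$, where $\varphi_1\in\W(X)$ is the contribution of the characters that are $-1$ on $\gamma_j$. Thus $\varphi_1$ is divisible by $2^{n-1}$ on the subspace $\{g_j=-1\}$. By assumption, it agrees there with some $\psi\in\I^{n-1}(X)$, and $(g_j-1)\varphi_1=(g_j-1)\psi\in\I^n(X)$.
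\end{proof}

\section{Compatibility with blow-ups}\label{s:blow}

This section contains the main technical result. Fix a labelled wall system $K$ and two of its walls, numbered $1$ and $2$. Put $\sigma=(s_1,s_2)$ and $Z=\{\sigma=0\}$. No transversality is assumed.

\subsection{Blow-ups and arcs}

\begin{definition}
The \emph{blow-up} $\Bl K$ is the set of pairs $(k,\Lambda)$, where $\Lambda$ is a line in $L_{1,k}\oplus L_{2,k}$ containing $\sigma(k)$. The two walls are replaced by three: the bundle $\Lambda$ with section $s_0'=\sigma$, and the bundles $\operatorname{Hom}(\Lambda,L_i)$ with the projections $s_i'$, for $i=1,2$. The other walls are pulled back, and so is the labelling, via $o_i=o_i'(o_0')$.
\end{definition}

Write $o_0'=(\cos(\pi\rho/2)\,o_1,\sin(\pi\rho/2)\,o_2)$. This identifies the chambers of $\Bl K$ with the pairs $(a,\rho)\in\widehat K\times[0,1]$ such that
\begin{equation}\label{prop}
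(|s_1|,|s_2|)\ \text{is a multiple of}\ (\cos(\pi\rho/2),\sin(\pi\rho/2)).
\end{equation}
Call $S\subset J$ \emph{odd} if it contains exactly one of $1,2$. Reversing $o_0'$ reverses both $o_1$ and $o_2$, while $o_1'$ can be reversed at $\rho=1$ and $o_2'$ at $\rho=0$. Hence a quadruple of chambers lies in $\cQ(\Bl K)$ if it has the form
\begin{equation}\label{crit}
\bigl((a,\rho),(a^S,\rho),(b,\rho'),(b^S,\rho')\bigr),\quad\text{with $\rho=\rho'\in\{0,1\}$ if $S$ is odd.}
\end{equation}

Fix a triangulation of $K$ whose closed stars are small and in which the zero sets of the $s_j$ are full subcomplexes.

\begin{definition}
For each ordered pair $h=(a,a')$ of chambers lying over vertices $v,v'$ of $Z$, attach to $K$ an arc from $v$ to $v'$. Extend $L_j$ trivially over the arc, so that its unit vectors in $a$ and $a'$ are both positive. Extend $s_j$ by zero if $s_j(v)=s_j(v')=0$, and otherwise by a section that is positive on the interior. Add a new wall $(L_h,s_h)$ whose section vanishes only at the midpoint of the arc and changes sign there. We denote the resulting wall system by $K^+$.
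\end{definition}

The labelling extends to $K^+$ with $\gamma_h=\ell(a)\ell(a')$. The chambers over the arc have the labels of $a^S$ and $a'^S$, where $S$ consists of walls vanishing at both ends. So the chambers of $K^+$ and of $\Bl K^+$ have labels in $\ell(\widehat K)$.

\subsection{The lifting theorem}

\begin{theorem}\label{lift}
For every $X$-point $\zeta$ of $K$, there is an $X$-point $\zeta'$ of $\Bl K^+$ with $\ell\zeta'=\ell\zeta$. If $\chi$ is a character of $V$ with $\chi(\gamma_1)=-1$, it suffices to attach the arcs with $\chi(\gamma_h)=1$.
\end{theorem}

\begin{proof}
For each small $\eta>0$ we construct a continuous map $\zeta_\eta\colon X\to\widehat{K^+}\times[0,1]$ with the same labels as $\zeta$. We then show that, as $\eta\to0$, all limits of images of squares lie in $\cQ(\Bl K^+)$. By Proposition~\ref{approx}, this proves the theorem. The difficulty is the last condition in \eqref{crit}. The squares for which we cannot meet it will be moved to the midpoints of the arcs, where they can be paired differently.

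\smallskip
(1) \emph{Cells.} By Corollary~\ref{ury}, we can cover $X$ by finitely many clopen even sets $U_i$ such that $\xi(U_i)$ has diameter less than $\eta$. Call the atoms of the Boolean algebra they generate \emph{cells}. For each cell $c$, choose a vertex $v_c$ whose open star contains $\xi(c)$. If $s_j\circ\xi$ has a zero on $c$, then $s_j(v_c)=0$.

Two cells $c,c'$ are \emph{distant} if no $\xi(U_i)$ meets both $\xi(c)$ and $\xi(c')$. A subset of $X$ is \emph{wide} if it meets two distant cells. A pair of points is \emph{close} if it is not wide. Its $\xi$-image then has diameter less than $3\eta$, so we can speak of the set of $o_j$ that it reverses; the pair is \emph{odd} if this set is odd. If both pairs of a pairing are close, they reverse the same set.

A wide set is \emph{thin} if it meets only two cells $c,c'$, and $o_j$ is constant on its part in $c$ and on its part in $c'$ for every $j$ such that $s_j(v_c)\ne0$ or $s_j(v_{c'})\ne0$. For a wide set of the form $X_r$ we have:
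\begin{enumerate}[(A)]
\item If $r$ does not move $\xi$, then $x$ and $xr$ lie in the same cell for all $x\in X_r$, and the set reversed by $\{x,xr\}$ is independent of $x$. We call $r$ odd if this set is odd.
\item If $r$ moves $\xi$, then $X_r$ is thin and $r$ interchanges its two cells.
\end{enumerate}
In case (A), each $U_i$ misses some pair $\{y,yr\}$ in $X_r$, so $U_i\cap X_r$ is $r$-stable by evenness. In case (B), each $U_i$ misses one of the two fibres of $\xi|_{X_r}$, so by evenness it contains all or none of the other. Moreover, if $o_j$ differs at two points $x,y$ of one fibre, it differs at $xr,yr$, so that $s_j\circ\xi$ vanishes on both fibres.

By (A), a wide square has two points in each of two distant cells, and $\xi$ is constant on each of these two pairs.

\smallskip
(2) \emph{Odd squares.} Let $\cP$ be the compact set of wide squares in which these two pairs are odd. For $P\in\cP$, let $t_P$ be the direction of this pairing. By (B), either $E(P)=X_{t_P}$ or $E(P)$ is thin. In both cases $E(P)$ and $X_{t_P}$ meet the same cells.

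An \emph{upper family} is a closed subset $\cA\subset\cP$ such that $P\in\cA$, $P'\in\cP$ and $E(P)\subset E(P')$ imply $P'\in\cA$. Put $B(\cA)=\bigcup_{P\in\cA}E(P)$. We claim:
\begin{enumerate}
\item[(C)] Let $Q$ be a square which meets $B(\cA)$ but lies in no $E(P)$ with $P\in\cA$. Then $Q$ has a direction $r$ such that all $E(P)$ with $P\in\cA$ that meet $Q$ are $r$-stable. Moreover, either $r=1$, or $X_r$ is wide and $r$ neither moves $\xi$ nor is odd.
\end{enumerate}
For degenerate $Q$, take $r=1$. Otherwise write $E(Q)=X_r$. Every $E(P)$ in question lies in $X_r$ and is $r$-stable, by Lemma~\ref{env}. If $r$ moves $\xi$, put $P'=(x,xt_P,xr,xrt_P)$ with $x\in P$. If $r$ is odd, put $P'=(x,xr,y,yr)$ with $x,y\in P$ in distant cells. In either case $P'\in\cP$ and $E(P')\supset X_r\supset E(P)$. Then $P'\in\cA$ and $Q\subset E(P')$, a contradiction. This proves (C). In particular, $B(\cA)$ is closed and even.

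\smallskip
(3) \emph{Choice of sides.} Let $\cP_0$, respectively $\cP_1$, consist of the $P\in\cP$ whose envelope meets a cell on which $s_1\circ\xi$, respectively $s_2\circ\xi$, has no zero. Let $\cP_*$ consist of those whose envelope is not thin. These are upper families. One of $s_1\circ\xi$, $s_2\circ\xi$ vanishes identically on $X_{t_P}$, so $\cP_0\cap\cP_1=\emptyset$.

Call $P,P'\in\cP_*$ equivalent if some $E(P'')$ with $P''\in\cP_*$ meets both envelopes. By Lemma~\ref{env}(b), this is the same as asking that some such $E(P'')$ contain both. So we have a closed equivalence relation whose classes are upper families. We claim that the compact Hausdorff quotient is totally disconnected.

Let $D\subset K$ be closed and small. The set $X_D=\xi^{-1}(D)$ is empty or a subspace, and $o_1\otimes o_2$ defines a function $g\colon X_D\to\{\pm1\}$ with even fibres. For a class $\cC$, the closed set $A_\cC=B(\cC)\cap\{g=1\}$ is even in $X_D$, by (C). Given a second class $\cC'$, choose a clopen even subset $U$ of $X_D$ with
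\[
A_\cC\subset U\subset\{g=1\}\setminus A_{\cC'}.
\]
Suppose $P\in\cP_*$ and $E(P)=X_{t_P}$ meets $X_D$. Each pair $\{x,xt_P\}$ in $X_D$ has exactly one point with $g=1$. Since $U$ is even, either all these points lie in $U$ or none does. Both alternatives are closed conditions on $P$ and depend only on its class. So the closed set of classes $\cC$ for which $B(\cC)$ meets $X_D$ is totally disconnected. Finitely many such sets cover the quotient, and the claim follows from the sum theorem for dimension zero.

The images of $\cP_*\cap\cP_0$ and $\cP_*\cap\cP_1$ in the quotient are closed and disjoint. Separate them by a clopen partition, pull this back to $\cP_*$, and add $\cP_0$ and $\cP_1$ to the respective parts. We obtain disjoint upper families
\[
\cS_0\supset\cP_0,\qquad \cS_1\supset\cP_1,\qquad \cS_0\cup\cS_1\supset\cP_*.
\]
By Lemma~\ref{env}(b), the sets $B(\cS_0)$ and $B(\cS_1)$ are disjoint.

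\smallskip
(4) \emph{The angle.} Apply Lemma~\ref{steps} to $B(\cS_1)\subset X\setminus B(\cS_0)$. Take for $\Pi'$ all pairings, and for $\Pi$ those whose pairs each lie in one cell and are not odd; the hypothesis holds by (A) and (C). We obtain a locally constant $\rho_0\colon X\to[0,1]$ equal to $i$ on $B(\cS_i)$. In the situation of (A),
\begin{equation}\label{inv}
|\rho_0(x)-\rho_0(xr)|\le\eta\quad\text{for all }x\in X_r.
\end{equation}
To see this, take $y\in X_r$ in another cell and note that only the pairing of $(x,xr,y,yr)$ with direction $r$ can lie in $\Pi$.

Call a pairing \emph{good} if both pairs are close, $\rho_0$ varies by at most $\eta$ on each, and either the pairs are not odd, or the square lies in $\cP$ and $\rho_0$ is identically $0$ or identically $1$ on it. Call a square \emph{bad} if it has no good pairing. Both conditions are clopen. A square that is not wide has a pairing that is not odd. Hence a bad square lies in $\cP$, and $\rho_0$ varies by at most $\eta$ on it without being identically $0$ or identically $1$.

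\smallskip
(5) \emph{The bad squares.} Let $\cA$ be the upper family of all $P\in\cP$ such that $\rho_0$ is neither identically $0$ nor identically $1$ on $E(P)$. It contains the bad squares and is disjoint from $\cS_0\cup\cS_1$. Thus for $P\in\cA$ the envelope is thin, and both $s_1\circ\xi$ and $s_2\circ\xi$ have zeros on each of its cells.

Fix a total order on the cells. The \emph{type} of $P\in\cA$ consists of its two cells $c<c'$ and the constant values of those $o_j$ which occur in the definition of thinness. The squares of a given type $\theta$ form an upper family $\cA_\theta$, and the sets $B(\cA_\theta)$ are pairwise disjoint. Choose pairwise disjoint clopen even neighbourhoods $Y_\theta$ of them, consisting of points of $c\cup c'$ at which these $o_j$ have the recorded values.

Apply Lemma~\ref{steps} again, now to $B(\cA)\subset\bigcup_\theta Y_\theta$. Let $\Pi$ consist of the good pairings each of whose pairs lies in one cell and, for every $\theta$, inside or outside $Y_\theta$. Let $\Pi'$ consist of $\Pi$ and all pairings of bad squares. We check the hypothesis. A square contained in some $E(P)$ with $P\in\cA$ is bad, or has a good pairing, which then lies in $\Pi$. For any other square meeting $B(\cA)$, the pairing in (C) lies in $\Pi$, by (A), \eqref{inv} and the evenness of the $Y_\theta$.

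We obtain $\tau\colon X\to[0,1]$, equal to $1$ on all bad squares. Every other square on which $\tau$ is not identically zero has a pairing in $\Pi$ on whose pairs $\tau$ varies by at most $\eta$.

\smallskip
(6) \emph{The map.} For each type, choose chambers $a,a'$ over $v_c,v_{c'}\in Z$ with the recorded values, and hence an arc $h=(a,a')$. The value of $o_1$ is not recorded, so we can arrange $\chi(\gamma_h)=1$ if required.

For $x\in Y_\theta$, transport $\zeta(x)$ along the segment from $\xi(x)$ to the vertex of its cell, and then along the corresponding half of this arc to the midpoint. This is a path of chambers with constant label. Parametrize its two pieces linearly by $[0,\frac12]$ and $[\frac12,1]$, and let $\zeta^+(x)$ be its point at time $\tau(x)$. Outside the $Y_\theta$, put $\zeta^+=\zeta$.

Choose $\delta=\delta(\eta)\to0$ such that $|s_1|$ and $|s_2|$ vary by at most $\delta^2$ on sets of diameter $3\eta$. Let $\omega\colon K\to[0,1]$ be $0$ where $|\sigma|\le\delta$, equal to $1$ where $|\sigma|\ge2\delta$, and linear in $|\sigma|$ in between. Where $\sigma\ne0$, let $\rho_\sigma$ be the value of $\rho$ determined by \eqref{prop}. Put
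\[
\rho=\rho_0+(\omega\circ\xi)\cdot(\rho_\sigma\circ\xi-\rho_0),\qquad \zeta_\eta=(\zeta^+,\rho).
\]
If $\omega(\xi(x))>0$, then $s_1\circ\xi$ or $s_2\circ\xi$ has no zero on the cell of $x$. In particular, $\rho=\rho_0$ on the $Y_\theta$.

\smallskip
(7) \emph{The limit.} Let $\eta\to0$. Limit points of $\zeta_\eta(X)$ satisfy \eqref{prop}. This is clear outside the $Y_\theta$. On the $Y_\theta$, the points $\xi(x)$ approach $Z$, and so do the segments, because $Z$ is a full subcomplex; on the arcs we have $\sigma=0$.

Consider squares that are not bad. Use the pairing from (5), or any good pairing if $\tau$ vanishes on the square. The two points of a pair are either unmoved, or follow nearby paths for nearly equal times. Only finitely many vertices and arcs occur, independently of $\eta$. So the distance in $K^+$ within each pair tends to zero, and both pairs still reverse the same set. The variation of $\rho$ on each pair is at most $\eta+O(\delta)$.

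If the pairs are odd, then $\rho=\rho_0$ on the square $P$. Indeed, suppose they reverse $o_1$ and $\omega(\xi(x))>0$ for some $x\in P$. Then $s_1(\xi(x))=0$ and $|s_2(\xi(x))|>\delta$. So $\rho_\sigma(\xi(x))=1$ and $P\in\cP_1$, whence $\rho_0(x)=1$. The case of $o_2$ is symmetric. Thus the limits have the form \eqref{crit}.

Finally, all four points of a bad square are sent to the midpoint of one arc, two from each side. For every wall of $K^+$, the product of the four unit vectors is $1$. So in any pairing both pairs reverse the same set, and in some pairing this set is not odd. Since $\rho$ varies by at most $\eta$ on the square, the limits again have the form \eqref{crit}.
\end{proof}

\section{Monomial models}\label{s:mono}

Lemma~\ref{signs} and Theorem~\ref{lift} allow two operations on wall systems: adding a section of a product of the given line bundles, and blowing up two walls. In this section we show that these suffice to make finitely many polynomials monomial. The bookkeeping with derivatives and remainders is that of the Cohen--H\"ormander proof of quantifier elimination \cite[\S1.4]{BCR}.

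Let $\PP$ be a product of real projective spaces, with the homogeneous coordinates as walls and with affine coordinates $y_1,\dots,y_d$. Let $\Sigma$ be a finite set of nonzero polynomials containing the $y_i$, and let $\Omega\subset\R^d$ be the set where none of them vanishes. For $m\in\Z^J$ we write $s^m=\bigotimes s_j^{m_j}$, and similarly $L^m$ and $o^m$, identifying $L_j^{-1}$ with $L_j$. We write $f\lesssim g$ if $f/g$ is bounded, and $f\asymp g$ if also $g\lesssim f$.

\begin{definition}
A \emph{model} for $\Sigma$ is a wall system $M$ with semialgebraic maps $\Omega\to M\to\PP$ whose composite is the inclusion, such that no $s_j$ vanishes on $\Omega$. Each $y\in\Omega$ then defines a chamber $\hat y$, and we require:
\begin{enumerate}
\item[(M1)] For each $f\in\Sigma$, some $fs^{-m}$ extends to a nowhere vanishing section on $M$.
\item[(M2)] Let $a$ be a chamber over $w$, and for each $j$ with $s_j(w)=0$ let $(r_{j,\nu})_\nu$ be a positive null sequence. Then there are $y_\nu\in\Omega$ with $\hat y_\nu\to a$ and $|s_j(y_\nu)|/r_{j,\nu}\to1$ for these $j$.
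\item[(M3)] If $\hat y_\nu\to a$ and $f(y_\nu')/f(y_\nu)\to1$ for all $f\in\Sigma$, then $\hat y_\nu'\to a$ and $|s_j(y_\nu')|/|s_j(y_\nu)|\to1$ for all $j$.
\end{enumerate}
\end{definition}

Comparing the sections in (M1) with $o^m$ defines a labelling $\ell_\Sigma\colon\widetilde M\to\{\pm1\}^\Sigma$ whose value at $\hat y$ is the vector of signs of the $f(y)$. Clearly $\PP$ is a model for any set consisting of the $y_i$ and some constants. The next lemma is a version of the familiar principalization of monomial ideals by blow-ups in codimension two, cf.\ \cite{DP}.

\begin{lemma}\label{toric}
The blow-up of a model along two walls is a model. Any function on $\Omega$ built from the $|s_j|$ by products, quotients, maxima and minima becomes $\asymp|s^m|$ for some $m$ after finitely many such blow-ups.
\end{lemma}

\begin{proof}
Since $s_i=s_i'(s_0')$, conditions (M1) and (M3) are inherited. So is (M2) away from the centre. Over the centre, let $r_{0,\nu}'$ be the prescribed size of $s_0'$. Let $r_{i,\nu}'$ be the prescribed size of $s_i'$ if this section vanishes at the given point, and its absolute value there otherwise. Apply (M2) with $r_{i,\nu}=r_{0,\nu}'r_{i,\nu}'$.

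For the second claim it suffices to treat $\min(1,|s^m|)$. We must separate all walls $i,j$ with $m_i>0>m_j$. Blowing up such a pair separates it and creates a wall with exponent $m_i+m_j$, lying over their intersection. Let $e$ be the largest absolute value of an exponent in an intersecting pair of opposite signs. First blow up the pairs with exponents $(e,-e)$. Then blow up the other such pairs involving $\pm e$. A wall created in this second stage has smaller absolute exponent, of the same sign as its parent of exponent $\pm e$, and it meets no wall of exponent $\mp e$. So $e$ drops after finitely many steps.
\end{proof}

\begin{proposition}\label{mono}
Every finite set of nonzero polynomials is contained in a set $\Sigma$ which has a model obtained from $\PP$ by finitely many steps, each of which is a blow-up of two walls or the addition of a wall with bundle $L^q$ for some $q$. All intermediate systems are models. An addition adjoins one polynomial, whose coordinate of the labelling compares the new unit vector with $o^q$.
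\end{proposition}

\begin{proof}
(1) Enlarge the given set, together with the $y_i$, to a finite set $\Sigma$ with the following property. If $z$ is the last variable occurring in $A\in\Sigma$, then $A'=\partial A/\partial z$ lies in $\Sigma$. So does every nonzero pseudo-remainder of $A$ by a $Q\in\Sigma$ with last variable $z$ and $\deg_zQ\le\deg_zA$. This is achieved by descending induction on the last variable and the degree.

Starting from the constants and the $y_i$, we adjoin the members of $\Sigma$ in increasing order of last variable and degree. Suppose $M$ is a model for the set $\Sigma_0$ reached so far, and let $A$ be the next polynomial, of degree $e$ in its last variable $z$. Let $Q$ range over the members of $\Sigma_0$ involving $z$, and let $R_Q$ be the remainder of $A$ by $Q$. It is zero, or a member of $\Sigma_0$ divided by a constant and by members not involving $z$. Put
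\[
r=\min_Q\frac{|Q|}{|Q'|},\qquad
\kappa_Q=\frac{|Q|}{|Q'|\,r}\ge1,\qquad
\mu_Q=\max(|A'|r,|R_Q|),\qquad
\lambda=\min_Q\mu_Q\kappa_Q^e.
\]
By Lemma~\ref{toric} we may assume $r\asymp|s^p|$ and $\lambda\asymp|s^q|$. We show that $As^{-q}$ extends continuously to $M$, and that adding it as a wall gives a model.

(2) Fix $w\in M$ and trivialize the $L_j$ near $w$, so that $s^p$ and $s^q$ become real functions. By (M1) and (M2), a Laurent monomial in the $s_j$ and the members of $\Sigma_0$ which is bounded near $w$ has a limit at $w$.

For $f\in\Sigma_0$ or $f=R_Q\ne0$, let $f_y(u)$ be the value of $f$ at $y$ with $z$ replaced by $z+s^p(y)u$, divided by $f(y)$. This is a polynomial in $u$ with constant term $1$. As $|f^{(i+1)}|r\le|f^{(i)}|$, each coefficient is bounded by a constant multiple of the preceding one. So $f_y$ tends to a polynomial $f_w$ as $y\to w$. For any complex root $\beta$ of $Q_y$ we have
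\begin{equation}\label{taylor}
A(y)=R_Q(y)\,(R_Q)_y(\beta)-A'(y)s^p(y)\int_0^\beta (A')_y(u)\,du,
\end{equation}
the first term being omitted if $R_Q=0$. The derivative of $Q_y$ at $0$ is minus the sum of the inverses of its roots, so there is a root with $|\beta|\lesssim\kappa_Q$. Hence $|A|\lesssim\mu_Q\kappa_Q^e$ for every $Q$, and therefore $\max(|A|,|A'|r)\lesssim\lambda$.

By the definition of $r$, some $Q_w$ is nonconstant. Choose such a $Q$ of least degree. The linear coefficient of $Q_w$ is nonzero, so $\kappa_Q$ is bounded near $w$. If $R_Q\ne0$, then $(R_Q)_w=1$ by minimality. Choose roots $\beta_y$ of $Q_y$ converging to a root of $Q_w$. Then \eqref{taylor} gives $|R_Q|\lesssim\max(|A|,|A'|r)$, so that near $w$
\begin{equation}\label{size}
\lambda\asymp\mu_Q\asymp\max(|A|,|A'|r).
\end{equation}
Thus $R_Qs^{-q}$ and $A's^{p-q}$ are bounded and have limits at $w$. By \eqref{taylor}, so has $As^{-q}$. As $\Omega$ is dense in $M$, this gives the continuous extension, which is semialgebraic.

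(3) Conditions (M1) and (M3) are clear, and so is (M2) where the new section does not vanish. Suppose it vanishes at $w$, and choose $y_\nu$ as in (M2) for the old walls. By \eqref{size}, $A's^{p-q}$ has a limit $c\ne0$ at $w$. Replace $z$ by $z+s^p(y_\nu)u$ in $y_\nu$, evaluate $A$, and divide by $s^q(y_\nu)$. The resulting polynomials in $u$ converge to $c\int_0^u(A')_w$, which has a simple zero at $0$.

For large $\nu$ they therefore take the values of any prescribed null sequence, at real points $u_\nu\to0$. The corresponding points $y_\nu'$ satisfy $f(y_\nu')/f(y_\nu)\to1$ for all $f\in\Sigma_0$. By (M3) for $M$, they have all the required properties.
\end{proof}

\section{The signature conjecture}\label{s:proof}

We first realize a given form on a wall system, and then compare it with a form over a rational function field.

\begin{proposition}\label{start}
Let $\varphi\in\W(X)$ be divisible by $2^n$. There are a labelled wall system $K$, an $X$-point $\zeta$ and an integral combination $\Phi$ of characters of $V$ such that $\Phi\ell\zeta=\varphi$ and $\Phi$ is divisible by $2^n$ on all of $\ell(\widehat K)$.
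\end{proposition}

\begin{proof}
Write $\varphi=\sum a_k$ with $a_k\in G$. By compactness there are disjoint pairs $(u_i,v_i)$, $1\le i\le m$, including the pairs $(a_k,1)$, with the following property: if a character $x$ with $x(-1)=-1$ satisfies $(x(u_i),x(v_i))\ne(-1,-1)$ for all $i$, then $2^n$ divides $\sum x(a_k)$.

Let $V=\{\pm1\}^{2m}$, and let $\Phi$ be the sum of the coordinates corresponding to the $a_k$. Let $C\subset V$ be the set of vectors in which no pair equals $(-1,-1)$. Let $V_0\subset V$ be the coset of vectors coming from characters with $x(-1)=-1$. Then $\Phi$ is divisible by $2^n$ on $C\cap V_0$.

Each $(u_i,v_i)$ is an admissible map to a three-element set, which we identify with $\Z/3$. Together they form a grid map, since every pairing is short for $N=3$. Give each factor of $(\R/3\Z)^m$ three walls, vanishing simply at the three integer points, and label its three intervals by the three values of $(u_i,v_i)$. Theorem~\ref{rect}(a) gives an $X$-point: a pair which crosses the wall between two intervals takes these two values of $(u_i,v_i)$, and then so does the other pair. The labels of all chambers lie in $C$.

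The coset $V_0$ is defined by equations $\chi=c$, where $\chi$ is a character and $c=\pm1$. We impose them one at a time. Call a wall \emph{transverse} if $\chi(\gamma_j)=-1$. If two transverse walls meet, apply Theorem~\ref{lift} to them, using only arcs with $\chi(\gamma_h)=1$. This separates the two walls, creates no further transverse wall, and keeps disjoint walls disjoint. So we may assume that the transverse walls are pairwise disjoint.

Now restrict $K$ to the closed set of points over which there is a chamber with $\chi\ell=c$. In such chambers, the $o_j$ of all transverse walls are uniquely determined by the point, and they depend continuously on it. Substitute them into $\ell$ and discard the transverse walls. The $X$-point is retained, and all chambers now satisfy $\chi\ell=c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Elements of $\I^n(X)$ are divisible by $2^n$. The converse is clear for $n\le1$. For $n=2$, every element of $\I(X)$ is congruent to some $1-g$ modulo $\I^2(X)$, and $1-g$ is divisible by $4$ only if $g=1$. So let $n\ge3$, assume the theorem for $n-1$, and let $\varphi,K,\zeta,\Phi$ be as in Proposition~\ref{start}.

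\smallskip
(1) \emph{Passage to a function field.} Add the trivial bundle with section $1$ as a wall. For each wall, complete $s_j$ to a family of sections without common zero; for the trivial bundle, include the coordinates of $K\subset\R^N$. Add all these sections as walls with $\gamma_j=1$, using Lemma~\ref{signs}. After multiplying sections by positive functions, $K$ becomes a closed subset of a product $\PP$ of projective spaces, with the induced walls.

Each coordinate of $\ell$ compares some $o^m$ with a nowhere vanishing section of $L^m$ over $K$. Approximate these sections by regular sections on $\PP$. This extends $\ell$ to a neighbourhood $O$ of $K$, where off the walls its coordinates are the signs of rational functions $b_i$. Shrinking $O$, we may assume that $\Phi\ell$ is divisible by $2^n$ on all chambers over $O$. Choose a regular function $g$ on $\PP$ which is positive on $K$ and negative outside $O$.

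By the Artin--Lang theorem, the form $\Phi((b_i)_i)$ over $\R(y_1,\dots,y_d)$ has signature divisible by $2^n$ at every ordering with $g>0$. By Theorem~\ref{DM}, it agrees at these orderings with an integral combination of $n$-fold Pfister forms, whose entries we may take to be polynomials. Apply Proposition~\ref{mono} to these entries. We obtain a set $\Sigma$ and models $\PP=M_0,M_1,\dots,M_e$. The combination of Pfister forms defines a function $\Psi\colon\{\pm1\}^\Sigma\to\Z$, and
\[
\Phi\ell(\hat y)=\Psi\ell_\Sigma(\hat y)\quad\text{for all $y\in\Omega$ with $g(y)>0$.}
\]
Let $N_i\subset M_i$ be the preimage of $K$. From now on, $\ell$ denotes the labelling of $N_i$ by both the pulled-back labels and the signs of the polynomials adjoined so far. By (M2),
\begin{equation}\label{identity}
\Phi=\Psi\quad\text{on }\ell(\widehat{N_e}).
\end{equation}

\smallskip
(2) \emph{Lifting up to a two-dimensional set.} Call a labelled wall system $K'$ a \emph{$\delta$-approximation} of $N_i$ if it is the union of closed semialgebraic sets $K^\flat$ and $K^\sharp$ with $\dim K^\sharp\le2$, and there is a semialgebraic map $\pi\colon K^\flat\to N_i$ such that the following hold over $K^\flat$:
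\begin{itemize}
\item each wall $(L_j,s_j)$ of $N_i$ corresponds to a wall of $K'$ with bundle $\pi^*L_j$ and with section at distance less than $\delta$ from $\pi^*s_j$;
\item the sections of all other walls vanish nowhere;
\item when these other walls are oriented by their sections, the labelling is the pullback of that of $N_i$.
\end{itemize}
We claim that for all $i$ and all $\delta>0$ there is a $\delta$-approximation $K'$ of $N_i$ such that $\Phi$ is divisible by $2^n$ on $\ell(\widehat{K'})$, together with an $X$-point $\zeta'$ satisfying $\Phi\ell\zeta'\equiv\varphi$ modulo $\I^n(X)$.

Given such a $K'$, we may assume in addition that
\begin{equation}\label{general}
\text{any $k$ walls meet $K^\sharp$ in a set of dimension at most $2-k$.}
\end{equation}
Indeed, add to each section in turn a small generic linear combination of generating sections, and apply Lemma~\ref{perturb}.

The claim holds for $i=0$ with $K'=K$. If $N_{i+1}$ is obtained by adding a wall $(L^q,s)$, extend $\pi^*s$ to a section of $L^q$ on $K'$, define the new coordinate of $\ell$ by the same rule, and use Lemma~\ref{signs}.

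Suppose that $N_{i+1}=\Bl N_i$. Take a $\delta'$-approximation $K'$ of $N_i$ satisfying \eqref{general}, and form $\Bl K'^+$. By Theorem~\ref{lift}, it has an $X$-point with unchanged labels. The centre meets the union of $K^\sharp$ and the arcs in dimension at most one, so the preimage of this union has dimension at most two. On the preimage of $K^\flat$, the map $(k,\Lambda)\mapsto(\pi(k),\Lambda)$ takes values in the projective bundle of $L_1\oplus L_2$ over $N_i$. As $\delta'\to0$, its image approaches $N_{i+1}$ uniformly. Compose it with a neighbourhood retraction onto $N_{i+1}$, and identify the fibres of the line bundles at nearby points. For small $\delta'$, this makes $\Bl K'^+$ a $\delta$-approximation of $N_{i+1}$. The claim follows.

\smallskip
(3) \emph{The error term.} Take $K'$ and $\zeta'$ for $i=e$, satisfying \eqref{general}. For small $\delta$, all chambers over $K^\flat$ have labels in $\ell(\widehat{N_e})$. The coordinates of $\ell\zeta'$ belong to $G$, so $\Psi\ell\zeta'\in\I^n(X)$. Moreover,
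\[
\Phi\ell\zeta'-\Psi\ell\zeta'=\sum_v\bigl(\Phi(v)-\Psi(v)\bigr)\mathbf 1_{C_v},\qquad C_v=\{x\in X:\ell\zeta'(x)=v\},
\]
where $v$ runs over the values of $\ell\zeta'$. All coefficients are divisible by $2^n$, and the sets $C_v$ are basic.

Suppose the coefficient of $v$ is nonzero, and let $F$ be a finite fan containing a point $x\in C_v$. By \eqref{identity}, the point $\xi'(x)$ lies in $K^\sharp$, so at most two walls vanish there. The admissible map $\xi'$ takes at most two values on $F$, and the fibre containing $x$ is $F$ or a coset of index two. On this fibre, $\ell\zeta'$ takes at most four values. Hence $|C_v\cap F|$ is a power of two and at least $|F|/8$.

By Theorem~\ref{known}(d), $8\cdot\mathbf 1_{C_v}$ is a threefold Pfister form. Since $n\ge3$, we get $2^n\mathbf 1_{C_v}\in\I^n(X)$. Therefore $\varphi\equiv\Phi\ell\zeta'\equiv\Psi\ell\zeta'\equiv0$ modulo $\I^n(X)$.
\end{proof}

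\begin{corollary}\label{cor}\leavevmode
\begin{enumerate}[(a)]
\item For every space of orderings, $\varphi\mapsto2^{-n}\varphi$ embeds $\I^n(X)/\I^{n+1}(X)$ into the group of continuous functions $X\to\Z/2$. Multiplication by $2$ is an injection $\I^n/\I^{n+1}\to\I^{n+1}/\I^{n+2}$.
\item For all $n$ and $d$ there is a number $p(n,d)$ such that, over every space of orderings, each $d$-dimensional form with signatures divisible by $2^n$ is a sum of at most $p(n,d)$ terms $\pm\prod_{i=1}^n(1-g_i)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (a) is immediate from Theorem~\ref{main}. For (b), recall that reduced special groups form an elementary class in which isometry of forms of a given dimension is first-order \cite{DM00}. The form $\langle a_1,\dots,a_d\rangle$ is divisible by $2^n$ if and only if $\prod_i(1+e_ia_i)=0$ for every sign vector $(e_i)$ whose sum is not divisible by $2^n$. This is a first-order condition. So is being a sum of at most $p$ terms as above, for each fixed $p$. The claim follows from Theorem~\ref{main} and the compactness theorem.
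\end{proof}

\begin{thebibliography}{OVV07}

\bibitem[ABR96]{ABR}
C.\ Andradas, L.\ Br\"ocker and J.\ M.\ Ruiz.
Constructible sets in real geometry.
Ergebnisse der Mathematik und ihrer Grenzgebiete 33. Springer, 1996.

\bibitem[BCR98]{BCR}
J.\ Bochnak, M.\ Coste and M.-F.\ Roy.
Real algebraic geometry.
Ergebnisse der Mathematik und ihrer Grenzgebiete 36. Springer, 1998.

\bibitem[DP85]{DP}
C.\ De Concini and C.\ Procesi.
Complete symmetric varieties II. Intersection theory.
Adv.\ Stud.\ Pure Math.\ 6 (1985), 481--513.

\bibitem[DM98]{DM98}
M.\ Dickmann and F.\ Miraglia.
On quadratic forms whose total signature is zero mod $2^n$.
Invent.\ Math.\ 133 (1998), 243--278.

\bibitem[DM00]{DM00}
M.\ Dickmann and F.\ Miraglia.
Special groups: Boolean-theoretic methods in the theory of quadratic forms.
Mem.\ Amer.\ Math.\ Soc.\ 145 (2000), no.~689.

\bibitem[DM03]{DM03}
M.\ Dickmann and F.\ Miraglia.
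Lam's conjecture.
Algebra Colloq.\ 10 (2003), 149--176.

\bibitem[GM07]{GM07}
P.\ G\l adki and M.\ Marshall.
The pp conjecture for spaces of orderings of rational conics.
J.\ Algebra Appl.\ 6 (2007), 245--257.

\bibitem[GM15]{GM15}
P.\ G\l adki and M.\ Marshall.
Quotients of index two and general quotients in a space of orderings.
Fund.\ Math.\ 229 (2015), 255--275.

\bibitem[Lam77]{Lam}
T.\ Y.\ Lam.
Ten lectures on quadratic forms over fields.
Conference on Quadratic Forms 1976, Queen's Papers in Pure and Appl.\ Math.\ 46, 1977.

\bibitem[Mar80]{Mar80}
M.\ Marshall.
The Witt ring of a space of orderings.
Trans.\ Amer.\ Math.\ Soc.\ 258 (1980), 505--521.

\bibitem[Mar96]{Mar96}
M.\ Marshall.
Spaces of orderings and abstract real spectra.
Lecture Notes in Mathematics 1636. Springer, 1996.

\bibitem[Mar02]{Mar02}
M.\ Marshall.
Open questions in the theory of spaces of orderings.
J.\ Symbolic Logic 67 (2002), 341--352.

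\bibitem[OVV07]{OVV}
D.\ Orlov, A.\ Vishik and V.\ Voevodsky.
An exact sequence for $K^M_*/2$ with applications to quadratic forms.
Ann.\ of Math.\ 165 (2007), 1--13.

\bibitem[Voe03]{Voe}
V.\ Voevodsky.
Motivic cohomology with $\Z/2$-coefficients.
Publ.\ Math.\ IH\'ES 98 (2003), 59--104.

\end{thebibliography}
\end{document}
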